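\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\mA}{\mathbb{A}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mG}{\mathbb{G}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mF}{\mathcal{F}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\title{Killing \'etale cohomology by finite flat covers:\\ dimension at most eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on a smooth quasi-projective variety of dimension at most eight in characteristic zero
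every \'etale cohomology class of positive degree with finite coefficients vanishes on a finite flat cover.
In arbitrary dimension we obtain a finite cover which is flat outside codimension nine.
\end{abstract}

\section{Introduction}

In~\cite{BG71} Bloch and Gieseker show that a line bundle on a smooth projective variety~$X$ acquires an $m$-th root on a finite flat cover.
By a theorem of Gabber (see~\cite{dJ}) every torsion class in $H^2(X,\mG_m)$ comes from a Severi--Brauer scheme, so it too vanishes on a finite flat cover.
Through the Kummer sequence these two results say that every class in $H^2(X,\mu_m)$ can be killed by such a cover.
In degree one the same is true because a torsor trivializes itself.
All of these arguments use a geometric object representing the class, and none of them extends to higher degrees.

If flatness is dropped, the degree no longer matters.
Bhatt proves in~\cite{Bh12} that on an excellent noetherian scheme every class of positive degree with coefficients in a finite flat commutative group scheme is killed by a finite surjective morphism.
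For Stein spaces of finite dimension Benoist has recently shown, by means of Oka theory,
that classes of positive degree with coefficients in $\mZ/m\mZ$ are killed by finite \emph{flat} covers (\cite{Ben26}, Theorem~1.7).
This article deals with the corresponding question for smooth algebraic varieties.
For curves and surfaces it is answered by Bhatt's theorem, since normal surfaces are Cohen--Macaulay.
We know of no answer in the literature when both the dimension and the degree are at least three.

The two obvious strategies fail.
First, one cannot make a given finite cover flat by enlarging it.
If $Y_0 \to X$ is a normal cover in characteristic zero and $Y \to Y_0$ is finite and surjective,
the trace exhibits $\mO_{Y_0}$ as a direct summand of~$\mO_Y$.
So $Y$ can be flat over~$X$ only if $Y_0$ is.
Second, the flat covers which are easy to write down are of little use.
If $Y \subset X \times \mP^r$ is a smooth complete intersection of $r$ ample divisors,
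the weak Lefschetz theorem shows that no nonzero geometric class of degree at most $\dim X$ vanishes on~$Y$.
Nevertheless, we prove the following.

\begin{theorem} \label{theoremintro}
 Let~$X$ be a smooth quasi-projective variety of dimension at most~$8$ over a field of characteristic zero
 and~$\mF$ a locally constant sheaf of finite abelian groups on~$X$.
 For every $i \geq 1$ and every $\alpha \in H^i(X,\mF)$ there is a finite flat surjective morphism $f: Y \to X$ with $f^*\alpha = 0$.
\end{theorem}

In particular, the classes in $H^i(X,\mG_m)$ vanish on finite flat covers for all $i \geq 2$.
Over~$\mC$, every integral cohomology class of positive degree becomes divisible by any given integer on a finite flat cover.
The scheme~$Y$ is Cohen--Macaulay, but we do not claim that it is smooth.
For~$X$ of arbitrary dimension the proof yields a finite cover which is flat outside a closed subset of codimension at least~$9$ (see Theorem~\ref{maintheorem}).
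We do not know whether this subset can be removed, so the question remains open in dimension nine and higher.

Let us describe the method for projective~$X$ and coefficients $\Lambda = \mZ/m\mZ$.
After an alteration,~$\alpha$ is supported on a divisor with normal crossings.
By purity it is then killed by covers which are sufficiently ramified along this divisor.
This is the technique used by H\"ubner on arithmetic surfaces in~\cite{Hue17}, Sections~4 and~5.
It provides a birational morphism $\pi: X' \to X$ such that $\pi^*\alpha$ vanishes on a finite flat cover of~$X'$ (see Section~\ref{ramification}).
The real task is to get rid of the modification~$\pi$.

To this end we start from the identity $\alpha = \pi_*\pi^*\alpha$ and move the graph of~$\pi$ until it is finite over~$X$.
The outcome is an expression
\begin{equation} \label{sumoftraces}
 \alpha = \sum_\nu \pm\, \psi_{\nu *}\, g_\nu^*\, \pi^*\alpha,
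\end{equation}
where $\psi_\nu: Z_\nu \to X$ is a finite cover with smooth total space and $g_\nu: Z_\nu \to X'$ is a morphism which need not be compatible with the projections to~$X$.
We get there by blowing up graphs and intersecting with powers of the exceptional divisors, a device taken from Koll\'ar and Voisin~\cite{KV24}.
Iterating it, we gain enough smoothness to bound the embedding dimensions of the fibers of~$\psi_\nu$ (see Section~\ref{graphs} and Section~\ref{intersections}).

Each class $g_\nu^*\pi^*\alpha$ is killed by a flat cover of~$Z_\nu$, and on the Galois closure of~$\psi_\nu$ its trace is the sum of its conjugates.
So everything depends on the flatness of the Galois closure.
Where the fibers have embedding dimension at most two, this follows from Haiman's theorem on the isospectral Hilbert scheme~\cite{Hai01}, the geometric form of the $n!$ theorem.
Embedding dimension three occurs where a certain square matrix has corank three.
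This happens in codimension $3^2 = 9$, which explains the bound in Theorem~\ref{theoremintro}.

\section{Galois closures of finite covers} \label{galoisclosures}

Up to and including Section~\ref{intersections} we work over an algebraically closed field~$k$ of characteristic zero.
Varieties are integral, and points are closed points.
We fix $m \geq 1$, set $\Lambda = \mZ/m\mZ$, and identify~$\Lambda$ with~$\mu_m$, so that Tate twists can be ignored.
Cohomology means \'etale cohomology.
A \emph{cover} of a scheme is a finite surjective morphism onto it.
Its source is not required to be reduced or irreducible.

Let~$X$ be a smooth variety and $\psi: Z \to X$ a flat cover of degree~$N$ such that~$Z$ is smooth but possibly disconnected.
It is \'etale over a dense open subscheme $X_0 \subseteq X$.
For $z \in Z$ we write~$\mu(z)$ for the length of the local ring of the fiber $Z_{\psi(z)}$ at~$z$.
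The embedding dimension of this ring is the dimension of $\ker(d\psi_z)$.

\begin{definition}
 The \emph{Galois closure}~$\tilde{Z}$ of~$\psi$ is the closure in the $N$-fold product $Z \times_X \dots \times_X Z$
 of the set of $N$-tuples of pairwise distinct points lying over~$X_0$, endowed with the reduced scheme structure.
 We denote by $h: \tilde{Z} \to X$ the structure morphism and by $p_1,\ldots,p_N: \tilde{Z} \to Z$ the projections.
\end{definition}

The morphism~$h$ is a cover, and over~$X_0$ it is a torsor under the symmetric group.
The next two lemmas are the usual description of a transfer as a sum over conjugates.

\begin{lemma} \label{multiplicities}
 Let $y \in \tilde{Z}$ and $x = h(y)$.
 Every point~$z$ of~$Z_x$ occurs exactly~$\mu(z)$ times among $p_1(y),\ldots,p_N(y)$.
\end{lemma}

\begin{proof}
 We may assume that~$X$ is affine.
 Choose $u \in \mO(Z)$ taking pairwise distinct values at the points of~$Z_x$, and let $\chi \in \mO(X)[t]$ be the characteristic polynomial of multiplication by~$u$.
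 The identity
 \[
  h^*\chi = \prod_{j=1}^N (t - p_j^*u)
 \]
 holds over~$X_0$ and therefore on all of the reduced scheme~$\tilde{Z}$.
 At~$y$ its left hand side specializes to $\prod_{z \in Z_x} (t-u(z))^{\mu(z)}$.
\end{proof}

\begin{lemma} \label{conjugates}
 For every $\gamma \in H^i(Z,\Lambda)$ we have
 \[
  h^*\psi_*\gamma = p_1^*\gamma + \ldots + p_N^*\gamma
 \]
 in $H^i(\tilde{Z},\Lambda)$, where~$\psi_*$ denotes the Gysin map.
\end{lemma}

\begin{proof}
 Under the identification $H^i(Z,\Lambda) = H^i(X,\psi_*\Lambda)$ the Gysin map is induced by the trace morphism $\psi_*\Lambda \to \Lambda$
 (see~\cite{SGA4}, Exp.~XVII, 6.2.3 and Exp.~XVIII, 2.9).
 On the stalk at~$x$ the trace is given by
 \[
  (\lambda_z)_{z \in Z_x} \mapsto \sum_z \mu(z)\lambda_z.
 \]
 Since $h = \psi \circ p_j$, adjunction provides a morphism
 \[
  \epsilon_j: h^*\psi_*\Lambda = p_j^*\psi^*\psi_*\Lambda \to \Lambda.
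 \]
 It induces~$p_j^*$ on cohomology, and on the stalk at~$y$ it sends $(\lambda_z)_z$ to $\lambda_{p_j(y)}$.
 By Lemma~\ref{multiplicities} the pullback of the trace morphism and $\epsilon_1 + \ldots + \epsilon_N$ agree on the stalks at all closed points.
 As the sheaves are constructible, the two morphisms are equal.
\end{proof}

We now turn to the flatness of~$h$.
Let~$H_N$ be the Hilbert scheme of~$N$ points in~$\mA^2$.
It is smooth and irreducible of dimension~$2N$ by~\cite{Fog68}.
The \emph{isospectral Hilbert scheme} is
\[
 I_N = \big(H_N \times_{\Sym^N \mA^2} (\mA^2)^N\big)_{\mathrm{red}}.
\]
Over the open subscheme of~$H_N$ parametrizing reduced subschemes it is the torsor of orderings of the~$N$ points.

\begin{theorem}[Haiman] \label{haiman}
 The scheme~$I_N$ is irreducible, normal, and Cohen--Macaulay.
 Consequently, $I_N \to H_N$ is finite and flat of degree~$N!$.
\end{theorem}

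This is proved in~\cite{Hai01}, Section~3 over~$\mC$.
It holds over~$k$ because the schemes in question are defined over~$\mQ$
and their formation commutes with extensions of fields of characteristic zero.

\begin{proposition} \label{planarflat}
 Let $x \in X$ be a point such that~$Z_x$ has embedding dimension at most two at each of its points.
 Then~$h$ is flat over a neighborhood of~$x$.
\end{proposition}

\begin{proof}
 Each connected component of~$Z_x$ embeds into~$\mA^2$.
 After translating the images to distinct points we obtain a closed immersion $Z_x \hookrightarrow \mA^2$.
 Lift its two coordinate functions to the preimage~$Z_U$ of an affine neighborhood~$U$ of~$x$.
 By Nakayama's lemma they define a closed immersion $Z_U \hookrightarrow U \times \mA^2$ once~$U$ is small enough.
 As~$\psi$ is flat, this immersion is classified by a morphism $U \to H_N$.
 Set
 \[
  W = U \times_{H_N} I_N \subseteq U \times (\mA^2)^N.
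 \]
 This is a closed subscheme, which is finite and flat over~$U$ by Theorem~\ref{haiman}.

 The scheme $h^{-1}(U)$ is also closed in $U \times (\mA^2)^N$.
 Over $U \cap X_0$ both subschemes equal the torsor~$W_0$ of orderings of the fibers of~$\psi$, and~$W_0$ is reduced.
 By definition $h^{-1}(U)$ is the schematic closure of~$W_0$.
 The same holds for~$W$, since~$\mO_W$ is a torsion free $\mO_U$-module.
 Hence $h^{-1}(U) = W$.
\end{proof}

\begin{definition} \label{almostplanar}
 A cover $\psi: Z \to X$ of a smooth variety is \emph{almost planar} if it is flat,~$Z$ is smooth, and the closed subset
 \[
  \Sigma(\psi) = \{ z \in Z \mid \dim \ker(d\psi_z) \geq 3 \}
 \]
 has codimension at least~$9$ in~$Z$.
\end{definition}

Here and below the empty set has infinite codimension.
By Proposition~\ref{planarflat} the Galois closure of an almost planar cover is flat over the complement of $\psi(\Sigma(\psi))$,
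a closed subset of codimension at least~$9$.

\section{Setup and first reductions} \label{setup}

Let~$X$ be a smooth variety.
We call a cover of~$X$ \emph{admissible} if it is flat over the complement of a closed subset of codimension at least~$9$.
For $\dim X \leq 8$ the admissible covers are precisely the flat ones.
We denote by
\[
 K^i(X) \subseteq H^i(X,\Lambda)
\]
the set of classes which vanish on some admissible cover.
We want to show that the inclusion is an equality if $i \geq 1$ and~$X$ is quasi-projective.

\begin{lemma} \label{formal}
 The following assertions hold:
 \begin{enumerate}[label=(\roman*)]
  \item $K^i(X)$ is a subgroup of $H^i(X,\Lambda)$.
  \item Restriction to a dense open subscheme~$U$ maps $K^i(X)$ to $K^i(U)$.
  \item Let $f: X_1 \to X$ be a flat cover by a smooth variety and $\alpha \in H^i(X,\Lambda)$.
        If $f^*\alpha \in K^i(X_1)$, then $\alpha \in K^i(X)$.
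 \end{enumerate}
\end{lemma}

\begin{proof}
 The fiber product of two admissible covers is admissible, and so is the restriction of an admissible cover to~$U$.
 This gives~(i) and~(ii).
 If $Y \to X_1$ is flat over the complement of~$B$, then $Y \to X$ is flat over the complement of~$f(B)$.
 Since $f(B)$ and~$B$ have the same codimension, we obtain~(iii).
\end{proof}

\begin{proposition} \label{firstreductions}
 Assume that~$X$ is projective and let $\alpha \in H^i(X,\Lambda)$.
 Let $\pi: X' \to X$ be a birational morphism from a smooth projective variety with the following two properties:
 \begin{enumerate}[label=(\arabic*)]
  \item The class~$\pi^*\alpha$ vanishes on a flat cover of~$X'$.
  \item There are finitely many almost planar covers $\psi_\nu: Z_\nu \to X$, morphisms $g_\nu: Z_\nu \to X'$, and signs~$\varepsilon_\nu$ such that
        $\pi_* = \sum_\nu \varepsilon_\nu\, \psi_{\nu *}\, g_\nu^*$ on $H^i(X',\Lambda)$.
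 \end{enumerate}
 Then $\alpha \in K^i(X)$.
\end{proposition}

\begin{proof}
 As~$\pi$ is birational, the projection formula gives $\alpha = \pi_*\pi^*\alpha$.
 So condition~(2) yields the expression~(\ref{sumoftraces}).
 By Lemma~\ref{formal}~(i) it suffices to treat one summand $\psi_*\gamma$, where $\psi: Z \to X$ is almost planar and $\gamma = g^*\pi^*\alpha$ for a morphism $g: Z \to X'$.

 Pulling back the cover of condition~(1) along~$g$, we find a flat cover $Z' \to Z$ on which~$\gamma$ vanishes.
 Let~$\tilde{Z}$ be the Galois closure of~$\psi$ and let $Y_j \to \tilde{Z}$ be the base change of $Z' \to Z$ along~$p_j$.
 Then
 \[
  Y = Y_1 \times_{\tilde{Z}} \dots \times_{\tilde{Z}} Y_N
 \]
 is a flat cover of~$\tilde{Z}$ on which all the classes $p_j^*\gamma$ vanish.
 By Lemma~\ref{conjugates} the class $\psi_*\gamma$ vanishes on~$Y$.
 The cover $\tilde{Z} \to X$ is admissible by Proposition~\ref{planarflat}, and hence so is $Y \to X$.
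\end{proof}

\section{Killing cohomology along a normal crossings divisor} \label{ramification}

This section serves two purposes.
We realize condition~(1) of Proposition~\ref{firstreductions}, and we prepare the reduction of the quasi-projective case to the projective one.
Both rest on the fact that ramification kills cohomology with support (compare~\cite{Hue17}, Corollary~4.2 and Proposition~5.4).
The required covers are provided by Kawamata's covering lemma (\cite{Kaw81}, Theorem~17; see also~\cite{EV92}, 3.19).

\begin{lemma}[Kawamata] \label{kawamata}
 Let~$X$ be a smooth projective variety and~$D$ a simple normal crossings (snc) divisor with irreducible components $D_1,\ldots,D_s$.
 There is a flat cover $f: X_1 \to X$ by a smooth projective variety such that $f^{-1}(D)$ is the support of an snc divisor
 and all multiplicities of each $f^*D_j$ are divisible by~$m$.
\end{lemma}

\begin{proposition} \label{support}
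 Let~$X$ be a smooth projective variety and~$D$ an snc divisor.
 There is a flat cover $f: X_1 \to X$ by a smooth projective variety such that
 \[
  f^*: H^i_D(X,\Lambda) \to H^i_{f^{-1}(D)}(X_1,\Lambda)
 \]
 is zero for all~$i$.
\end{proposition}

\begin{proof}
 Let $n = \dim X$ and let~$j$ be the inclusion of $X - D$.
 Consider the spectral sequence
 \[
  E_2^{a,b} = H^a(X,\underline{H}^b_D(\Lambda)) \Rightarrow H^{a+b}_D(X,\Lambda).
 \]
 The sheaf $\underline{H}^b_D(\Lambda)$ vanishes for $b \leq 1$ and is isomorphic to $R^{b-1}j_*\Lambda$ for $b \geq 2$.
 By purity the stalk of $R^*j_*\Lambda$ at a point~$x$ is the exterior algebra on the Kummer classes of local equations of the components of~$D$ through~$x$
 (see~\cite{Ill02}, Section~7).
 In particular, only the~$n$ rows with $2 \leq b \leq n+1$ can be nonzero.
 The associated decreasing filtration on $H^i_D(X,\Lambda)$ therefore satisfies
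 \[
  F^{i-n-1} = H^i_D(X,\Lambda), \qquad F^{i-1} = 0.
 \]

 Let~$f$ be a cover as in Lemma~\ref{kawamata}.
 It pulls a local equation of~$D_j$ back to a unit times an $m$-th power.
 On a strict henselization the Kummer class of such a function is trivial.
 Hence the morphisms
 \[
  f^*\underline{H}^b_D(\Lambda) \to \underline{H}^b_{f^{-1}(D)}(\Lambda)
 \]
 vanish for all~$b$.
 It follows that~$f^*$ is zero on the $E_2$-terms and thus on the $E_\infty$-terms.
 In other words, it maps~$F^a$ into~$F^{a+1}$.
 Since $f^{-1}(D)$ is again the support of an snc divisor, we can repeat the construction.
 A composition of~$n$ such covers has the required property.
\end{proof}

\begin{corollary} \label{extension}
 For~$f$ as in Proposition~\ref{support} and every $\alpha \in H^i(X-D,\Lambda)$ the class~$f^*\alpha$ extends to~$X_1$.
\end{corollary}

\begin{proof}
 The obstruction is the boundary of~$f^*\alpha$ in $H^{i+1}_{f^{-1}(D)}(X_1,\Lambda)$.
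 It is the pullback of the boundary of~$\alpha$ and hence zero.
\end{proof}

The following proposition could also be deduced from~\cite{Bh12}.

\begin{proposition} \label{modification}
 Let~$X$ be a smooth projective variety and $\alpha \in H^i(X,\Lambda)$ with $i \geq 1$.
 There is a birational morphism $\pi: X' \to X$ from a smooth projective variety such that~$\pi^*\alpha$ vanishes on a flat cover of~$X'$.
\end{proposition}

\begin{proof}
 At the generic point of~$X$ the class~$\alpha$ is a Galois cohomology class of positive degree.
 So it vanishes over a finite extension of~$k(X)$.
 By resolution of singularities this extension has a smooth projective model $V \to X$ with an snc divisor $D \subset V$ such that~$\alpha$ vanishes on $V - D$.
 Then $\alpha|_V$ lifts to $H^i_D(V,\Lambda)$.
 By Proposition~\ref{support} it vanishes on a cover~$V_1$ of~$V$.

 The projective morphism $V_1 \to X$ is finite and flat of some degree $d \geq 1$ over a dense open subscheme~$U$ of~$X$.
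 This defines a section over~$U$ of the relative Hilbert scheme $\Hilb^d(V_1/X)$, which is projective over~$X$.
 Let~$X'$ be a projective resolution of singularities of the closure of this section.
 The universal family pulls back to a closed subscheme $Y' \subseteq X' \times_X V_1$ which is finite and flat of degree~$d$ over~$X'$.
 Since $Y' \to X$ factors through~$V_1$, the class~$\alpha$ vanishes on~$Y'$.
\end{proof}

\section{Blowing up graphs} \label{graphs}

It remains to deal with condition~(2) of Proposition~\ref{firstreductions}.
As a first step we express an arbitrary Gysin map in terms of a morphism which is smooth outside a subset of large codimension.
Blowing up the graph to improve a morphism is a construction of Koll\'ar and Voisin~\cite{KV24}, who use it to obtain flat morphisms.
We need to keep track of the locus of smoothness instead.

\begin{lemma} \label{onestep}
 Let $\varphi: V \to X$ be a morphism of smooth projective varieties and $n = \dim X \geq 1$.
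 Let~$V'$ be the blowup of $X \times V$ along the graph of~$\varphi$, with exceptional divisor~$E$ and projections $\varphi': V' \to X$ and $q: V' \to V$.
 \begin{enumerate}[label=(\roman*)]
  \item For all $\gamma \in H^*(V,\Lambda)$ we have
        \[
         \varphi_*\gamma = (-1)^{n-1}\varphi'_*([E]^n \cup q^*\gamma).
        \]
  \item If~$\varphi$ is smooth outside a closed subset of codimension at least~$r$,
        then~$\varphi'$ is smooth outside a closed subset of codimension at least $r+1$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 (i). The graph~$\Gamma$ is smooth of codimension~$n$ in $X \times V$.
 Thus~$V'$ is smooth, $E \to \Gamma \cong V$ is a $\mP^{n-1}$-bundle, and $\mO(E)$ restricts to $\mO(-1)$ on~$E$.
 Denoting the blowup morphism by~$b$, we obtain
 \[
  b_*([E]^n) = (-1)^{n-1}[\Gamma].
 \]
 The projection formula, applied to the embedding of the graph and then to~$b$, gives
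 \[
  \varphi_*\gamma = \pr_{X*}([\Gamma] \cup \pr_V^*\gamma) = (-1)^{n-1}\pr_{X*}b_*([E]^n \cup q^*\gamma).
 \]

 (ii). Outside~$E$ the morphism~$\varphi'$ coincides with the projection $X \times V \to X$ and is smooth.
 The restriction of~$\varphi'$ to~$E$ is the composition of the projective bundle $E \to V$ with~$\varphi$.
 Let $t \in E$ lie over a point where~$\varphi$ is smooth.
 Then $d\varphi'_t$ is already surjective on the tangent space of~$E$, so~$\varphi'$ is smooth at~$t$.
 Hence, if~$\varphi$ is smooth outside~$S$, then~$\varphi'$ is smooth outside $E \times_V S$.
 The codimension of $E \times_V S$ in~$V'$ exceeds that of~$S$ in~$V$ by one.
\end{proof}

\begin{proposition} \label{manysteps}
 Let $\varphi: V \to X$ be a morphism of smooth projective varieties which both have dimension $n \geq 1$, and set $e = n(n+1)$.
 There are a smooth projective variety~$T$ of dimension $n+e$, morphisms $p: T \to X$ and $g: T \to V$,
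 line bundles $M_1,\ldots,M_e$ on~$T$, and a sign~$\varepsilon$ with the following properties:
 \begin{enumerate}[label=(\roman*)]
  \item For all $\gamma \in H^*(V,\Lambda)$ we have
        \[
         \varphi_*\gamma = \varepsilon\, p_*(c_1(M_1) \cup \dots \cup c_1(M_e) \cup g^*\gamma).
        \]
  \item The morphism~$p$ is smooth outside a closed subset of codimension at least $n+1$.
 \end{enumerate}
\end{proposition}

\begin{proof}
 Starting with $(V_0,\varphi_0) = (V,\varphi)$, let $(V_{r+1},\varphi_{r+1})$ be obtained from $(V_r,\varphi_r)$ as in Lemma~\ref{onestep}.
 Then $\dim V_r = n + rn$, and~$\varphi_r$ is smooth outside a closed subset of codimension at least~$r$.
 Write $g_r: V_r \to V$ for the composition of the projections and $\eta_1,\ldots,\eta_r$ for the pullbacks to~$V_r$ of the classes of the exceptional divisors.
 We claim that
 \[
  \varphi_*\gamma = (-1)^{r(n-1)}\varphi_{r*}(\eta_1^n \cup \dots \cup \eta_r^n \cup g_r^*\gamma).
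 \]
 For $r = 0$ there is nothing to prove.
 The step from~$r$ to $r+1$ is Lemma~\ref{onestep}~(i) applied to the class in parentheses.
 Now take $T = V_{n+1}$.
\end{proof}

\section{General complete intersections} \label{intersections}

In the second step we represent the product of Chern classes in Proposition~\ref{manysteps} by almost planar covers.
Let us call a line bundle on a projective variety \emph{$n$-separating} if it is very ample
and any $n+1$ distinct points impose independent conditions on its global sections.
If~$A$ is very ample, $M$ is globally generated, and $n \geq 1$, then $A^{\otimes n} \otimes M$ is $n$-separating.
In particular, every line bundle is of the form $L \otimes L'^{-1}$ with~$L$ and~$L'$ both $n$-separating.

The finiteness assertion in the next lemma is a familiar slicing argument (compare~\cite{KrV04}).

\begin{lemma} \label{slicing}
 Let $p: T \to X$ be a morphism of smooth projective varieties with $\dim X = n \geq 1$ and $\dim T = n+e$, where $e \geq 1$.
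 Assume that~$p$ is smooth outside a closed subset of codimension at least $n+1$.
 Let $L_1,\ldots,L_e$ be $n$-separating line bundles on~$T$.
 Then there are sections $s_j \in H^0(T,L_j)$ whose common zero scheme~$Z$ is smooth of pure dimension~$n$ and an almost planar cover of~$X$.
\end{lemma}

\begin{proof}
 Let $T^\circ \subseteq T$ be the open subscheme where~$p$ is smooth, and set
 \[
  P = H^0(T,L_1) \times \dots \times H^0(T,L_e).
 \]
 For $s \in P$ denote by~$Z_s$ the common zero scheme and by $\psi_s: Z_s \to X$ the restriction of~$p$.
 By Bertini's theorem~$Z_s$ is nonempty and smooth of pure dimension~$n$ for general~$s$.
 Since $\dim(T - T^\circ) \leq e-1$, it is also contained in~$T^\circ$ for general~$s$.

 Next we bound the kernel of the differential.
 At a point $t \in Z_s \cap T^\circ$ the kernel of $d\psi_s$ is the kernel of the linear map
 \[
  (ds_1,\ldots,ds_e): \ker(dp_t) \to L_1|_t \oplus \dots \oplus L_e|_t
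 \]
 between two vector spaces of dimension~$e$.
 Let $I \subseteq T^\circ \times P$ be the closed subset of all pairs $(t,s)$ such that $t \in Z_s$ and this kernel has dimension at least three.
 As the~$L_j$ are very ample, the evaluation map
 \[
  P \to \bigoplus_j L_j \otimes \mO_{T,t}/\mathfrak{m}_t^2
 \]
 is surjective for every~$t$.
 The square matrices of corank at least three form a subset of codimension~$9$, or the empty set if $e < 3$.
 Hence each fiber of $I \to T^\circ$ has codimension at least $e+9$ in~$P$, and
 \[
  \dim I \leq (n+e) + \dim P - (e+9) = \dim P + n - 9.
 \]
 So the fiber of~$I$ over a general $s \in P$ has dimension at most $n-9$, and it is empty if $n \leq 8$.
 Altogether there is a dense open subset $\Omega \subseteq P$ such that for $s \in \Omega$
 the scheme~$Z_s$ is nonempty, smooth of pure dimension~$n$, and contained in~$T^\circ$, and $\Sigma(\psi_s)$ has codimension at least~$9$.

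 We now look for $s \in \Omega$ such that~$\psi_s$ is finite.
 We choose $s_1,\ldots,s_e$ successively, in such a way that $(s_1,\ldots,s_j)$ can be completed to a point of~$\Omega$ and all fibers of
 \[
  W_j = T^\circ \cap \{s_1 = \ldots = s_j = 0\} \to X
 \]
 have dimension at most $e-j$.
 Both conditions hold for $j = 0$.
 Suppose they hold for some $j < e$, and consider the constructible set
 \[
  B = \{(x,\sigma) \in X \times H^0(T,L_{j+1}) \mid \dim((W_j)_x \cap \{\sigma = 0\}) \geq e-j\}.
 \]
 A pair $(x,\sigma)$ belongs to~$B$ only if~$\sigma$ vanishes on one of the finitely many irreducible components of~$(W_j)_x$ of dimension $e-j$.
 Such a component has infinitely many points.
 Since~$L_{j+1}$ is $n$-separating, the sections vanishing on it form a subspace of codimension at least $n+1$.
 Consequently, $\dim B < \dim H^0(T,L_{j+1})$, and a general section lies outside the image of~$B$.
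 The sections~$\sigma$ for which $(s_1,\ldots,s_j,\sigma)$ can be completed to a point of~$\Omega$ form a nonempty open subset.
 So a general choice of~$s_{j+1}$ preserves both conditions.

 For the resulting $s \in \Omega$ we have $Z_s = W_e$.
 Thus~$\psi_s$ is proper and quasi-finite, hence finite.
 A finite morphism between smooth schemes of the same pure dimension is flat.
 As~$Z_s$ is nonempty and~$X$ is connected,~$\psi_s$ is also surjective.
\end{proof}

\begin{proposition} \label{moving}
 Let $\varphi: V \to X$ be a morphism of smooth projective varieties which both have dimension $n \geq 1$.
 There are finitely many almost planar covers $\psi_\nu: Z_\nu \to X$, morphisms $g_\nu: Z_\nu \to V$, and signs~$\varepsilon_\nu$ such that
 \[
  \varphi_* = \sum_\nu \varepsilon_\nu\, \psi_{\nu *}\, g_\nu^*
 \]
 on $H^*(V,\Lambda)$.
\end{proposition}

\begin{proof}
 Choose $T$, $p$, $g$, and $M_1,\ldots,M_e$ as in Proposition~\ref{manysteps}.
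 Write each $c_1(M_j)$ as a difference of the first Chern classes of two $n$-separating line bundles and expand the product.
 This expresses~$\varphi_*$ as a signed sum of maps of the form
 \[
  \gamma \mapsto p_*(c_1(L_1) \cup \dots \cup c_1(L_e) \cup g^*\gamma)
 \]
 with $n$-separating $L_1,\ldots,L_e$.
 For each of them let $\iota: Z \hookrightarrow T$ be a complete intersection as in Lemma~\ref{slicing}.
 Its cycle class is $c_1(L_1) \cup \dots \cup c_1(L_e)$.
 By the projection formula the above map equals $(p \circ \iota)_*(g \circ \iota)^*$.
\end{proof}

\section{The main result} \label{mainresult}

Both conditions of Proposition~\ref{firstreductions} are now available.
From here on the base field is no longer assumed to be algebraically closed.

\begin{theorem} \label{maintheorem}
 Let~$X$ be a smooth quasi-projective variety over a field~$k$ of characteristic zero and~$\mF$ a locally constant sheaf of finite abelian groups on~$X$.
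 Let $\alpha \in H^i(X,\mF)$ with $i \geq 1$.
 Then there are a finite surjective morphism $f: Y \to X$ and a closed subset $B \subset X$ of codimension at least~$9$ with the following properties.
 \begin{enumerate}[label=(\roman*)]
  \item The morphism~$f$ is flat over $X - B$.
  \item The class~$f^*\alpha$ vanishes in $H^i(Y,f^*\mF)$.
 \end{enumerate}
\end{theorem}

\begin{proof}
 Suppose first that~$k$ is algebraically closed, $\mF = \Lambda$, and~$X$ is projective.
 If~$X$ is a point, then $\alpha = 0$.
 Otherwise choose $\pi: X' \to X$ as in Proposition~\ref{modification}.
 It satisfies condition~(1) of Proposition~\ref{firstreductions} by construction and condition~(2) by Proposition~\ref{moving}.
 Hence $\alpha \in K^i(X)$.

 Next let~$X$ be quasi-projective, with~$k$ and~$\mF$ as before.
 Choose a smooth projective compactification~$\bar{X}$ whose boundary is an snc divisor.
 By Corollary~\ref{extension} there is a flat cover $\bar{X}_1 \to \bar{X}$ by a smooth projective variety
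 such that the pullback of~$\alpha$ to the preimage~$X_1$ of~$X$ extends to~$\bar{X}_1$.
 The extension lies in $K^i(\bar{X}_1)$ by the projective case.
 Lemma~\ref{formal}~(ii) and~(iii) show that $\alpha \in K^i(X)$.

 For arbitrary~$\mF$, still over an algebraically closed field, we may replace~$X$ by a connected finite \'etale cover and assume that~$\mF$ is constant.
 It is then a direct sum of sheaves of the form $\mZ/m\mZ$.
 We kill each component of~$\alpha$ by an admissible cover and take the fiber product of these covers.

 Finally, let~$k$ be arbitrary with algebraic closure~$\bar{k}$.
 Applying what we have shown to the connected components of~$X_{\bar{k}}$, we obtain a cover of~$X_{\bar{k}}$ and a closed subset with properties~(i) and~(ii).
 They descend to a cover $Y \to X_{k'}$ and a closed subset $B' \subset X_{k'}$ with property~(i), where~$k'$ is a finite extension of~$k$.
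 Since \'etale cohomology commutes with the limit over the finite extensions of~$k'$, we may enlarge~$k'$ so that~$\alpha$ vanishes on~$Y$.
 The composition $Y \to X_{k'} \to X$ and the image~$B$ of~$B'$ have the required properties.
\end{proof}

If $\dim X \leq 8$, the subset~$B$ is empty, and we obtain Theorem~\ref{theoremintro}.
The restriction on the dimension enters only through Proposition~\ref{planarflat}, which does not cover fibers of embedding dimension three.
We conclude with two consequences.
In degree two they follow from the theorems of Gabber and of Bloch and Gieseker recalled in the introduction.

\begin{corollary}
 Let~$X$ be a smooth quasi-projective variety of dimension at most~$8$ over a field of characteristic zero.
 For $i \geq 2$ every class in $H^i(X,\mG_m)$ vanishes on a finite flat cover of~$X$.
\end{corollary}

\begin{proof}
 As~$X$ is regular, $H^i(X,\mG_m)$ is a torsion group for $i \geq 2$ (\cite{Gro68}, Proposition~1.4).
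 By the Kummer sequence every class lifts to $H^i(X,\mu_r)$ for some~$r$.
 Apply Theorem~\ref{theoremintro} to such a lift.
\end{proof}

\begin{corollary}
 Let~$X$ be a smooth quasi-projective variety of dimension at most~$8$ over~$\mC$.
 For all $i,m \geq 1$ and every class~$\alpha$ in the singular cohomology group $H^i(X(\mC),\mZ)$
 there is a finite flat cover $f: Y \to X$ such that~$f^*\alpha$ is divisible by~$m$ in $H^i(Y(\mC),\mZ)$.
\end{corollary}

\begin{proof}
 By Artin's comparison theorem (\cite{SGA4}, Exp.~XVI, 4.1) singular and \'etale cohomology with coefficients in $\mZ/m\mZ$ agree on all schemes of finite type over~$\mC$.
 So Theorem~\ref{theoremintro} provides a finite flat cover on which the reduction of~$\alpha$ modulo~$m$ vanishes.
 The assertion follows from the long exact sequence associated with $0 \to \mZ \to \mZ \to \mZ/m\mZ \to 0$.
\end{proof}

\end{document}
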